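\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.75cm]{geometry}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Nonexistence in convex domains]{The optimal nonexistence bound for the critical Choquard and Brezis--Nirenberg equations in convex domains of dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brezis and Nirenberg proved in 1983 that, in a ball of $\R^3$, the Dirichlet problem for $-\Delta u=\lambda u+u^5$ has no positive solution when $\lambda\le\lambda_1/4$. We prove the same statement in every bounded convex $C^2$ domain of $\R^3$, both for this equation and for the upper critical Choquard equation with any $\alpha\in(0,3)$. No symmetry and no energy bound are assumed, and the constant $1/4$ is optimal. The result follows from a sharp lower bound for the boundary term of the Pohozaev identity. We obtain this bound from convexity properties of the probability that a Brownian bridge stays in the domain.
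\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the upper critical Choquard equation
\begin{equation}\label{ch}
\begin{cases}
-\Delta u-\lambda u=\displaystyle\Big(\int_\Omega\frac{u^{6-\alpha}(y)}{|x-y|^\alpha}\,dy\Big)u^{5-\alpha}&\text{in }\Omega,\\
u>0\ \text{ in }\Omega,\qquad u=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
together with its local counterpart
\begin{equation}\label{bn}
-\Delta u-\lambda u=u^5,\quad u>0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega.
\end{equation}
Here $\Omega\subset\R^3$ is a bounded $C^2$ domain, $\alpha\in(0,3)$, and a solution means a bounded weak solution in $H^1_0(\Omega)$. Solutions can exist only if $\lambda$ is smaller than the first Dirichlet eigenvalue $\lambda_1=\lambda_1(\Omega)$. The survey \cite{MS} describes the origin of \eqref{ch}.

Brezis and Nirenberg \cite{BN} showed that in a ball \eqref{bn} is solvable exactly when $\lambda_1/4<\lambda<\lambda_1$. Their proof of nonexistence uses the radial symmetry of solutions and a radial multiplier. In strictly star-shaped domains they excluded solutions for $\lambda$ below a small constant depending on the domain. Druet and Laurain \cite{DL} later proved that the Pohozaev obstruction is stable under suitable small perturbations.

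Least energy solutions are much better understood. Let $G_\lambda$ be the Dirichlet Green's function of $-\Delta-\lambda$, and let
\[
\phi_\lambda(x)=\lim_{y\to x}\Big(G_\lambda(x,y)-\frac1{4\pi|x-y|}\Big)
\]
be the Robin function. It tends to $-\infty$ at $\partial\Omega$, so it has a maximum point. Druet \cite{D} proved the conjecture of Brezis \cite{Br} that the Sobolev quotient of \eqref{bn} has a minimizer if and only if $\max\phi_\lambda>0$, that is, if and only if $\lambda$ exceeds a threshold $\lambda^*(\Omega)$. The study of \eqref{ch} was begun by Gao and Yang \cite{GY}. Recently J.~Gao \cite{G} proved that $\max\phi_\lambda>0$ yields a least energy solution of \eqref{ch} for every $\alpha$, and obtained the converse for small $\alpha$. Blow-up asymptotics are studied in \cite{G,WY}.

These criteria say nothing about positive solutions of higher energy, which do exist below $\lambda^*$ in domains such as annuli. It is natural to ask how much of the theorem for the ball survives when symmetry is replaced by convexity. Our main result is that its nonexistence half survives unchanged.

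\begin{Thm}\label{main}
Let $\Omega\subset\R^3$ be a bounded convex $C^2$ domain and let $\lambda\le\lambda_1(\Omega)/4$. Then \eqref{bn} has no solution, and \eqref{ch} has no solution for any $\alpha\in(0,3)$.
\end{Thm}

The constant cannot be increased, by \cite{BN} for \eqref{bn} and by the following consequence for \eqref{ch}.

\begin{Cor}\label{ball}
Let $\Omega$ be a ball and $\alpha\in(0,3)$. Then \eqref{ch} has a solution if and only if $\lambda_1/4<\lambda<\lambda_1$.
\end{Cor}

Theorem \ref{main} follows from a linear inequality.

\begin{Thm}\label{linear}
Let $\Omega\subset\R^3$ be a bounded convex $C^2$ domain, let $0<\lambda\le\lambda_1/4$, and let $x_0$ be a maximum point of $\phi_\lambda$. If $u\in H^1_0(\Omega)$ solves $-\Delta u-\lambda u=f$ with $0\le f\in L^\infty(\Omega)$ and $f\not\equiv0$, then
\begin{equation}\label{rellich}
\int_{\partial\Omega}(x-x_0)\cdot\nu\,|\nabla u|^2>2\lambda\int_\Omega u^2 .
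\end{equation}
\end{Thm}

\begin{Rem}
\begin{enumerate}
\item The proof of Theorem \ref{main} also covers the supercritical nonlinearities $u^q$ with $q>5$ and $(|x|^{-\alpha}*u^p)u^{p-1}$ with $p>6-\alpha$, as well as sums of all these terms.
\item One ingredient is the bound $\lambda^*\ge\lambda_1/4$ of Lemma \ref{upper}. It belongs to a conjecture of Wang \cite{W} (see also \cite{AdP}), and by itself it only excludes minimizers. This paper does not decide whether solutions exist for $\lambda_1/4<\lambda\le\lambda^*$.
\item The use of Gaussian concavity on path space goes back to Brascamp and Lieb \cite{BL} and Borell \cite{Bo}. The difficulty for $\lambda>0$ is that the factor $e^{\lambda t}$ in the heat kernel formula for $G_\lambda$ works against concavity. Moreover, \eqref{rellich} is sharp for the ball, so this loss has to be compensated exactly when $\Omega$ is nearly a ball. That is done in Proposition \ref{key}.
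\end{enumerate}
\end{Rem}

Section \ref{s2} contains the properties of Brownian bridges that we need. Section \ref{s3} gives two estimates for the Robin function, and Section \ref{s4} compares an arbitrary bridge with the bridge based at $x_0$. The main results are proved in Section \ref{s5}.

\medskip
\noindent\textbf{Notations.}
\begin{enumerate}
\item From now on $\Omega$ is bounded, convex and $C^2$. Its outer normal is $\nu$, and $p_t(x,y)$ is the kernel of the Dirichlet semigroup $e^{t\Delta}$.
\item For a function $F$ of $z\in(0,\infty)$ we put $\av F=\int_0^\infty Fe^{-z}dz$ and $\av F_{z_0}=e^{z_0}\int_{z_0}^\infty Fe^{-z}dz$.
\item Decimal constants are values of explicit one-dimensional expressions, rounded in the direction required by the inequality.
\end{enumerate}

\section{Preliminaries}\label{s2}

Let $B_\vartheta$, $0\le\vartheta\le1$, be $\sqrt2$ times a standard Brownian bridge in $\R^3$, and let $\mathbb P$ be its law on $C([0,1];\R^3)$. We use the following known results.

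\begin{Thm}\label{known}
\begin{enumerate}
\item \textup{(Ehrhard \cite{E})} Let $\mathcal N$ be the standard normal distribution function. Then $A\mapsto\mathcal N^{-1}(\mathbb P(A))$ is concave under Minkowski combinations of open convex sets.
\item \textup{(Brascamp--Lieb \cite{BL})} Suppose that $Fe^{|x|^2/4s}$ is log-concave on $\R^3$. Then $\operatorname{Var}\zeta\le2s\operatorname{Lip}(\zeta)^2$ for the probability measure proportional to $F\,dx$, and $(e^{\varepsilon\Delta}F)e^{|x|^2/4(s+\varepsilon)}$ is log-concave.
\item \textup{(\cite{BL}; Payne, see \cite{Sp})} The first eigenfunction $\psi$ of $\Omega$, normalized by $\max\psi=1$, is log-concave and satisfies $|\nabla\psi|^2\le\lambda_1(1-\psi^2)$.
\end{enumerate}
\end{Thm}

\begin{Lem}\label{sqrt}
The function $A\mapsto\sqrt{-\log\mathbb P(A)}$, and hence also $-\log\mathbb P(A)$, is convex under Minkowski combinations of open convex sets.
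\end{Lem}

\begin{proof}
By Ehrhard's inequality it suffices to show that $\sqrt F$ is convex, where $F(\eta)=-\log\mathcal N(-\eta)$. Put $k=F'-\eta$. Then $F''=F'k$, so we need $2F\ge F'/k$. Let $Z$ be standard normal. Conditionally on $Z>\eta$, the variable $Z-\eta$ has mean $k$ and variance $-k'$. Its hazard rate is increasing, so $-k'\le k^2$ (see \cite{BP}). Thus $(F'/k)'=F'(1-k'/k^2)\le2F'$. Both $F$ and $F'/k$ vanish at $-\infty$, and the claim follows.
\end{proof}

For $x,y\in\Omega$ define
\[
P(t)=P_{xy}(t)=(4\pi t)^{3/2}e^{|x-y|^2/4t}p_t(x,y),\qquad N=1-P,\qquad U=-\log P,\qquad H=tU'(t).
\]
With $\sigma=t^{-1/2}$, the Feynman--Kac formula reads $\sqrt{U(t)}=V(\sigma,\sigma x,\sigma y)$, where
\[
V(\sigma,\xi,\eta)^2=-\log\mathbb P\big((1-\vartheta)\xi+\vartheta\eta+B_\vartheta\in\sigma\Omega\ \text{ for all }\vartheta\big).
\]
By Lemma \ref{sqrt}, $V$ is jointly convex. Hence $\sqrt U$ is a positive convex function of $\sigma$ which tends to $0$ as $\sigma\to\infty$. In particular $H>0$, and $U$ is convex as a function of $1/t$. We may therefore define a smooth increasing bijection $R=R_{xy}$ of $(0,\infty)$ by
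\[
U\big(R(z)^2\big)=z .
\]
Since $P_{xy}=P_{yx}$, the convexity of $V$ also gives
\begin{equation}\label{mid}
R_{xy}\le R_{mm},\qquad m=(x+y)/2 .
\end{equation}

\begin{Lem}\label{hazard}
For all $x,y\in\Omega$ and $t>0$ we have $H(t)\ge\lambda_1t-3/2$.
\end{Lem}

\begin{proof}
We first show that $\log(p_s(x,\cdot)/p_s(y,\cdot))$ has Lipschitz constant at most $|x-y|/2s$. Using the free heat semigroup, let $F_k=e^{\varepsilon\Delta}(1_\Omega e^{\varepsilon\Delta})^{k-1}\delta_x$, and define $\tilde F_k$ in the same way from $y$. Let $L_k$ be the Lipschitz constant of $\zeta_k=\log(F_k/\tilde F_k)$. Then $L_1=|x-y|/2\varepsilon$.

Put $F^\theta=1_\Omega F_k^\theta\tilde F_k^{1-\theta}$. For a unit vector $n$,
\[
\partial_\theta\,n\cdot\nabla\log(e^{\varepsilon\Delta}F^\theta)(\xi)=\frac1{2\varepsilon}\operatorname{Cov}\big(n\cdot w,\zeta_k(w)\big),
\]
where $w$ has density proportional to $e^{-|w-\xi|^2/4\varepsilon}F^\theta(w)$. Theorem \ref{known}(2) applies to this density with $s=k\varepsilon/(k+1)$, and gives $L_{k+1}\le kL_k/(k+1)$. Hence $L_k\le|x-y|/2k\varepsilon$. Taking $\varepsilon=s/k$ and $k=2^j\to\infty$ proves the claim.

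Now let $p=p_{t/2}(x,\cdot)$, $\tilde p=p_{t/2}(y,\cdot)$ and $v=\sqrt{p\tilde p}\in H^1_0(\Omega)$. Then $p_t(x,y)=\int v^2$, and
\[
-\partial_tp_t(x,y)=\int\nabla p\cdot\nabla\tilde p=\int|\nabla v|^2-\frac14\int v^2\Big|\nabla\log\frac p{\tilde p}\Big|^2\ge\Big(\lambda_1-\frac{|x-y|^2}{4t^2}\Big)p_t(x,y).
\]
This is the assertion.
\end{proof}

\begin{Lem}\label{nbu}
For all $x,y\in\Omega$, $t>0$ and integers $k\ge1$,
\[
N(t/k)\le N(t)^k,\qquad H\ge(1+\sqrt2)\,\frac{\log(1+N)}{1+\sqrt N}.
\]
\end{Lem}

\begin{proof}
Write $B_\vartheta=(1-\vartheta)W_{\vartheta/(1-\vartheta)}$ with a Brownian motion $W$. By scaling, $N(1/\theta)$ is the probability that $W_s\notin\theta(\Omega-x)+s(\Omega-y)$ for some $s\ge0$. These convex sets are additive in $(\theta,s)$. The strong Markov property at the first such $s$ therefore gives
\[
N\big(1/(\theta+\theta')\big)\le N(1/\theta)\,N(1/\theta'),
\]
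and the first inequality follows.

Let $v^2=U(t)$ and $v_2^2=-\log(1-N(t)^2)$. Then $U(t/2)\le v_2^2\le Nv^2$ and $v^2-v_2^2=\log(1+N)$. The convexity of $\sqrt U$ in $\sigma$ yields $v-v_2\le(\sqrt2-1)H/v$, which implies the second inequality.
\end{proof}

In particular $\av{R^{-2}}<\infty$. When $\lambda_1\ge4$ we compare $R$ with the extremal case of Lemma \ref{hazard}. Define $\tau=\tau(z)>3/8$ by
\[
z=\bar U(\tau):=4\tau-\tfrac32-\tfrac32\log\tfrac{8\tau}3,\qquad\text{that is,}\qquad e^{-z}=C_0\tau^{3/2}e^{-4\tau},\quad C_0=(8e/3)^{3/2}.
\]
We put $h(z)=2H(R(z)^2)$ and $\bar h=8\tau-3$, so that $(\log R)_z=1/h$ and $(\log\sqrt\tau)_z=1/\bar h$.

\begin{Lem}\label{ref}
Let $\lambda_1\ge4$ and $c=R/\sqrt\tau$. Then $c\le1$ and $h\ge8R^2-3$. If $x=y$, then in addition $h\le\bar h$, the function $c$ is nondecreasing, and
\begin{equation}\label{tangent}
U(s^2R^2)\le z+\tfrac12(h+3)(s^2-1)-3\log s\qquad(s>0).
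\end{equation}
\end{Lem}

\begin{proof}
The first statements follow from Lemma \ref{hazard}, which gives $U\ge\bar U$ on $[3/8,\infty)$. By the eigenfunction expansion, $p_t(x,x)$ is log-convex in $t$. Thus $U+\frac32\log t$ is concave, which is \eqref{tangent}. Choosing $s^2=3/(h+3)$ and using $U\ge0$, we get $z\ge\bar U((h+3)/8)$. Hence $h\le\bar h$, and so $(\log c)_z\ge0$.
\end{proof}

Finally, set
\[
g_\lambda(R)=2\lambda\int_0^Re^{\lambda s^2}ds-\frac{e^{\lambda R^2}}R,\qquad g_\lambda'(R)=\frac{e^{\lambda R^2}}{R^2},\qquad g=g_1 .
\]
Since $G_\lambda=\int_0^\infty e^{\lambda t}p_t\,dt$, we have
\begin{equation}\label{Phi}
\Phi_\lambda(x):=4\pi^{3/2}\phi_\lambda(x)=\int_0^\infty\big(e^{\lambda s^2}P_{xx}(s^2)-1\big)\frac{ds}{s^2}=\av{g_\lambda(R_{xx})}.
\end{equation}

\section{Estimates for the Robin function}\label{s3}

The first estimate adapts the method of Ashbaugh and Benguria \cite{AB} and the comparison argument of Chiti \cite{Ch} to the Green's function.

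\begin{Lem}\label{upper}
If $0<\lambda\le\lambda_1/4$, then $\phi_\lambda\le0$ in $\Omega$.
\end{Lem}

\begin{proof}
By scaling let $\lambda=1$, and suppose that $\phi_1(0)>0$. Let $G=4\pi G_1(0,\cdot)$, let $G^\sharp(r)$ be its symmetric decreasing rearrangement, and put $m(r)=1+\int_0^rG^\sharp s^2ds$. The flux of $-\nabla G$ out of $\{G>t\}$ is $4\pi+\int_{\{G>t\}}G$. Hence the coarea formula and the isoperimetric inequality give $-r^2(G^\sharp)'\le m$ almost everywhere, as in \cite{T}.

Equality holds for $Z=r^{-1}\cos r$ and $m_Z=\cos r+r\sin r$. On $(0,\pi/2)$ the function $D=G^\sharp m_Z-Zm$ therefore satisfies
\[
D'=(G^\sharp)'m_Z-Z'm\ge0,\qquad D(0+)=4\pi\phi_1(0)>0,\qquad Z^2(G^\sharp/Z)'\ge D/r^2 .
\]
So $G^\sharp/Z$ is strictly increasing.

Let $\chi(r)=\sin(\min\{r,\pi/2\})$. The function $b=\chi'^2-3\chi^2$ is nonincreasing, changes sign once, and equals $-3$ for $r\ge\pi/2$. Moreover $\int_{\{r<\pi/2\}}Z^2b=0$. Using $G\chi\in H^1_0(\Omega)$ as a test function and then rearranging, we find
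\[
(\lambda_1-4)\int G^2\chi^2\le\int G^2b\le\int_{\{r<\pi/2\}}(G^\sharp/Z)^2Z^2b<0 .
\]
This contradicts $\lambda_1\ge4$.
\end{proof}

The second estimate says that a maximum point of $\phi_\lambda$ lies well inside $\Omega$.

\begin{Lem}\label{lower}
Let $\lambda_1=4$ and $0<\lambda\le1$. Let $x_0$ be a maximum point of $\phi_\lambda$, and put $R_0=R_{x_0x_0}$. Then $\av{R_0}_{z_0}\ge0.59\av{\sqrt\tau}_{z_0}$ for all $z_0\ge0$.
\end{Lem}

\begin{proof}
\textbf{Step 1.} We bound $\max\Phi_\lambda$ from below. Let $x_1$ be the maximum point of $\psi$ and $r=|x-x_1|$. Extend $\psi$ by zero and let $M(r)$ be the spherical mean of $\psi^2$. By Theorem \ref{known}(3), $M$ is nonincreasing and $(\Delta+16)(\psi^2-\frac12)\le0$ in $\R^3$. Thus $w=r(M-\frac12)$ satisfies $w''+16w\le0$, $w(0)=0$ and $w'(0)=\frac12$. It follows that $M\le\bar M$, where
\[
\bar M=\frac12\Big(1+\frac{\sin4r}{4r}\Big)\quad(r\le\pi/4),\qquad\bar M=\frac12\quad(r\ge\pi/4).
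\]
Let $\chi=1-\frac{12r}{5\pi}$ for $r\le\pi/4$ and $\chi=\frac25e^{-2(r-\pi/4)}$ for $r\ge\pi/4$. Put $Y=\chi/r$ and
\[
Q(M)=\int_0^\infty\Big(M\chi'^2+(4-\lambda)M\chi^2+\frac{M'\chi^2}r\Big)dr .
\]
Since $r^2Y'^2=\chi'^2-(\chi^2/r)'$, we have
\[
Q(\bar M)-Q(M)=\int_0^\infty r^2(\bar M-M)\big(Y'^2+(4-\lambda)Y^2\big)dr\ge0 .
\]

Let $G=4\pi G_\lambda(x_1,\cdot)$ and $\mathcal E(v,w)=\frac1{4\pi}\int_{\{r>\varepsilon\}}(\nabla v\cdot\nabla w-\lambda vw)$. Integration by parts shows that, up to $o(1)$ as $\varepsilon\to0$,
\[
\mathcal E(G,G)=\tfrac1\varepsilon+4\pi\phi_\lambda(x_1),\quad\mathcal E(G,\psi Y)=\tfrac1\varepsilon+\chi'(0),\quad\mathcal E(\psi Y,\psi Y)=\tfrac1\varepsilon+2\chi'(0)+Q(M).
\]
As $G-\psi Y\in H^1_0(\Omega)$ has nonnegative energy, $4\pi\phi_\lambda(x_1)\ge-Q(\bar M)$. Here
\[
\int_0^\infty\bar M\chi'^2=0.44428\ldots,\qquad\int_0^\infty\bar M\chi^2=0.37452\ldots,\qquad\int_0^\infty\frac{\bar M'\chi^2}r=-0.90478\ldots,
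\]
and therefore
\begin{equation}\label{massl}
\Phi_\lambda(x_0)\ge-1.84+0.66\lambda .
\end{equation}

\textbf{Step 2.} Since $R_0/\sqrt\tau$ is nondecreasing, it suffices to treat $z_0=0$. Put $\tilde R=0.59\sqrt\tau$ and suppose that $\av{R_0-\tilde R}<0$. Let $\hat g$ be the concave $C^1$ function which equals $g_\lambda$ for $R\le\lambda^{-1/2}$ and is affine beyond. The difference $R_0-\tilde R$ changes sign at most once, from negative to positive, while $\hat g'(\tilde R)$ is positive and nonincreasing. Hence
\[
\av{\hat g(R_0)}\le\av{\hat g(\tilde R)}+\av{\hat g'(\tilde R)(R_0-\tilde R)}\le\av{g_\lambda(\tilde R)}.
\]
Since $R_0\le\sqrt\tau$, we also have
\[
\av{(g_\lambda-\hat g)(R_0)}\le\frac{\lambda C_0}2\int_1^\infty(e^t-et)e^{-4t}dt\le0.011\lambda .
\]
The function $\lambda\mapsto\langle g_\lambda(\tilde R)\rangle$ is convex. It equals $-4\sqrt6/(9\cdot0.59)<-1.845$ at $\lambda=0$, and it is less than $-1.24$ at $\lambda=1$. Thus $\Phi_\lambda(x_0)\le-1.845+0.62\lambda$, contradicting \eqref{massl}.
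\end{proof}

\section{Comparison with the maximum point}\label{s4}

\begin{Prop}\label{key}
Let $0<\lambda\le\lambda_1/4$, let $x_0$ be a maximum point of $\phi_\lambda$, and put $R_0=R_{x_0x_0}$. Then for all $x,y\in\Omega$, with $R=R_{xy}$,
\[
\av{2\lambda\int_0^Re^{\lambda s^2}ds}\le\av{g_\lambda'(R)R_0}.
\]
\end{Prop}

Throughout this section we normalize so that $\lambda=1$, $\lambda_1\ge4$ and $x_0=0$. Let $m=(x+y)/2$ and $R_1=R_{mm}$. The quantities $c_i$, $h_i$ and $\Phi^i=\av{g(R_i)}$ refer to $R_i$, for $i=0,1$. By Lemma \ref{upper} and a direct computation,
\[
\Phi^1\le\Phi^0\le0,\qquad\av{g(\sqrt\tau)}=g\big(\sqrt{3/8}\big)+\tfrac16C_0e^{-9/8}\le0.077 .
\]
We use $\tau$ as the independent variable, and set
\[
d\mu=\frac{e^{\tau-z}}{\sqrt\tau}\,dz=\varrho\,d\tau,\qquad\varrho=C_0(4\tau-\tfrac32)e^{-3\tau},\qquad\omega_i=\frac{e^{R_i^2-\tau}}{c_i},\qquad\beta=\frac{R_1}{R_0}-1 .
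\]
Then
\begin{equation}\label{mu}
\mu(\tau\le1)\ge1.574,\qquad\mu(\tau\ge1)\le1.25,\qquad3\int_1^\infty(\tau-1)\,d\mu\le1.674 .
\end{equation}
We also put
\[
S=\av{g'(R_0)(R_1-R_0)}=\int\beta\omega_0\,d\mu,\qquad\tau_*=\tfrac{17}{24},\qquad W=\tau(\tau-\tfrac14).
\]

\begin{Lem}\label{near}
If $\Phi^1\ge-0.005$, then for $i=0,1$ we have $c_i^2\ge0.9$ on $[\tau_*,\infty)$ and $c_i^2\ge0.93$ on $[1,\infty)$.
\end{Lem}

\begin{proof}
Suppose that $c_i(\tau_1)\le c$. Then $c_i\le c$ for $\tau\le\tau_1$, and for $t\ge c^2\tau_1$ we can bound $P(t)$ by Lemma \ref{hazard}. Inserting both bounds in \eqref{Phi} gives
\[
\Phi^i\le g\big(c\sqrt{3/8}\big)+\frac{C_0}{2c}\int_{3/8}^{\tau_1}e^{-(4-c^2)\tau}d\tau+\frac{C_0}{6c^3}e^{-(4-c^2)\tau_1}.
\]
The right side is less than $-0.013$ for $(\tau_1,c^2)=(\tau_*,0.9)$, and less than $-0.008$ for $(\tau_1,c^2)=(1,0.93)$.
\end{proof}

\begin{Lem}\label{gain}
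We have $S\le0$. If $\Phi^1\ge-0.005$, then
\[
S\le-0.14\int_{\tau_*}^1\beta'^2\omega_0\,d\mu-0.77\int_1^\infty W\beta'^2\omega_0\,d\mu .
\]
\end{Lem}

\begin{proof}
\textbf{Step 1.} Let $R^\rho=R_{\rho m,\rho m}$ and $\dot R=\partial_\rho R^\rho|_{\rho=0}$. Since $(1-\rho)\Omega+\rho m\subset\Omega$, we have $R^\rho\ge(1-\rho)R_0$. So Fatou's lemma applies to the difference quotients of $g(R^\rho)$, and the maximality of $x_0$ gives
\begin{equation}\label{crit}
\int\frac{\dot R}{R_0}\,\omega_0\,d\mu=\av{g'(R_0)\dot R}\le0 .
\end{equation}
Fix $z$, and put $v=\sqrt z$ and $r=R_1/R_0$. The convex function $V$ lies above its tangent plane at $(1/R_0,0,0)$. Evaluating this at $(\sigma,\sigma m,\sigma m)$ with $1/\sigma=(1+\xi)R_1$, we obtain
\begin{equation}\label{plane}
h_0\Big(1+\frac{\dot R}{R_0}\Big)\ge r(1+\xi)\big(h_0-2v(v_\xi-v)\big),\qquad v_\xi^2:=U_{mm}\big((1+\xi)^2R_1^2\big).
\end{equation}
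The choice $\xi=0$ gives $\dot R/R_0\ge\beta$. Hence $S\le0$.

\textbf{Step 2.} Let $\Phi^1\ge-0.005$ and $\tau\ge\tau_*$. Put
\[
(\varepsilon,K)=(0.1,\ 2\bar h+3.2)\quad\text{for }\tau<1,\qquad(\varepsilon,K)=(0.07,\ 2\bar h+1.4)\quad\text{for }\tau\ge1 .
\]
By Lemmas \ref{ref} and \ref{near},
\begin{equation}\label{band}
h_-:=\bar h-\varepsilon(\bar h+3)\le h_i\le\bar h,\qquad r^{\pm1}\le(1-\varepsilon)^{-1/2}.
\end{equation}
Choose $\xi=(h_0-h_1)/K$. Then $|\xi|\le0.067$ for $\tau<1$, and $|\xi|\le0.05$ for $\tau\ge1$.

Let $\tau_1=(h_1+3)/8$ and $z_1=\bar U(\tau_1)\le z$. Inequality \eqref{tangent} says that $v_\xi^2\le z-z_1+\bar U((1+\xi)^2\tau_1)$. The function $s\mapsto\bar U(s^2)^{1/2}$ is concave for $s^2\ge3/8$, because this reduces to $\log q\ge\tanh(\log q)$ for $q\ge1$. Therefore
\[
v_\xi^2\le z+h_1\xi+\frac{h_1^2\xi^2}{4z_1}=\Big(v+\frac{h_1\xi}{2v}\Big)^2+\eta\xi^2,\qquad\eta=\frac{h_1^2(z-z_1)}{4zz_1}.
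\]
The bound $\log(1+q)\le q(6+q)/(6+4q)$ shows that $\bar h^2/z$ and $h_1^2/z_1$ are at most $\frac43(2\bar h+9)$. Also $z-z_1\le(\bar h-h_1)\bar h/(2\bar h+6)$. It follows that $1+h_1\xi/2z>0$ and
\[
2\eta\le(\bar h-h_1)\frac{4(2\bar h+9)^2}{9\bar h(\bar h+3)},\qquad\varsigma:=\frac{1+\xi}{1+h_1\xi/2z}\le\begin{cases}1.23,&\tau<1,\\1.1,&\tau\ge1.\end{cases}
\]
In the two ranges we have $\frac83\le\bar h<5$ and $\bar h\ge5$, respectively. In both,
\[
2h_1+2\eta\varsigma\le2\bar h+\varepsilon\Big(\frac{4\varsigma(2\bar h+9)^2}{9\bar h}-2\bar h-6\Big)_+\le K .
\]
Using $\sqrt{a^2+b}\le a+b/2a$, we conclude that
\[
(1+\xi)\big(h_0-2v(v_\xi-v)\big)\ge h_0+(h_0-h_1)\xi-(h_1+\eta\varsigma)\xi^2\ge h_0+\frac{(h_0-h_1)^2}{2K}.
\]
Since
\begin{equation}\label{bprime}
\beta'=\frac{r\bar h}{2\tau}\Big(\frac1{h_1}-\frac1{h_0}\Big),
\end{equation}
it follows from \eqref{plane} and \eqref{band} that
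\[
\frac{\dot R}{R_0}\ge\beta+w\beta'^2,\qquad w=\frac{2\sqrt{1-\varepsilon}\,\tau^2h_-^3}{K\bar h^2}.
\]
On $[\tau_*,1)$ the function $w$ is increasing, and $w(\tau_*)>0.14$. For $\tau\ge1$ and $q=1/\tau$,
\[
\frac wW=\frac{2\sqrt{0.93}\,(7.44-3q)^3}{(8-3q)^2(16-4.6q)(1-q/4)}.
\]
This is log-concave on $[0,1]$ and exceeds $0.77$ at both endpoints. The lemma now follows from \eqref{crit}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
\textbf{Step 1. Reduction to the midpoint.} Let
\[
j(R)=2\int_0^Re^{s^2}ds-g'(R)R_0=g(R)+g'(R)(R-R_0),\qquad J=\sup_{0<R\le R_1}j(R).
\]
By \eqref{mid} it suffices to prove $\av J\le0$. Write $d=R_1-R_0$, and define $\Theta$ and $\tilde\Theta$ by
\[
J=g(R_0)+2g'(R_0)d+\Theta=g(R_1)+g'(R_0)d+\tilde\Theta .
\]
The function $g''(R)=2e^{R^2}(R^2-1)/R^3$ is increasing. We claim that
\begin{equation}\label{theta}
\Theta\le\tfrac32g''(\max\{R_0,R_1\})d^2,\qquad\tilde\Theta\le1_{\{\tau>1\}}\min\big\{\tfrac32g''(\sqrt\tau)d^2,\ \sqrt\tau g'(\sqrt\tau)\big\}.
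\end{equation}
If $J=j(R_1)$, this follows from
\begin{equation}\label{taylor}
\Theta=d^2\int_0^1(2-\vartheta)g''(R_0+\vartheta d)\,d\vartheta,\qquad\tilde\Theta=\big(g'(R_1)-g'(R_0)\big)d .
\end{equation}

The derivative $j'$ has the sign of $1-R_0(R^2-1)/R^3$. So $j$ is increasing if $R_0\le\frac32\sqrt3$. Otherwise $j$ has one local maximum, which lies in $(1,\sqrt3)$, and its value is at most $2\int_0^{\sqrt3}e^{s^2}ds-\frac{\sqrt3}2e^3<0$. Hence $J\ne j(R_1)$ is possible only if $R_0>\frac32\sqrt3$, $1<R_1<R_0$ and $J<0$. In that case $\tilde\Theta\le R_0g'(R_0)$, and both $\Theta$ and $\tilde\Theta$ are at most $2g'(R_0)|d|-g(R_0)$. For $R\ge2$ we have $g(R)\ge e^{R^2}/2R^3$, and so $3gg''\ge2g'^2$. This gives $2g'(R_0)|d|-g(R_0)\le\frac32g''(R_0)d^2$, and \eqref{theta} is proved.

\textbf{Step 2. The case $\Phi^1\le-0.005$.} Put $D=0.077+|\Phi^1|$. Since $g'$ decreases on $(0,1]$ and $c_i$ is nondecreasing,
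\[
D\ge\av{g(\sqrt\tau)-g(R_i)}\ge(1-c_i(1))\,\mu(\tau\le1).
\]
Thus $|c_1-c_0|\le D/1.574$ for $\tau\ge1$. By \eqref{mu}, \eqref{theta} and $S\le0$,
\[
\av J\le\Phi^1+\min\{0.676D^2,\ 1.25\}.
\]
The right side is nonpositive, because $0.676(0.077+q)^2\le q$ for $0.005\le q\le1.25$.

\textbf{Step 3. The case $\Phi^1\ge-0.005$.} Let $\beta_1$ be the value of $\beta$ at $\tau=1$. Put $\gamma=\beta-\beta_1$ and $\kappa=-3\beta_1$. By \eqref{band}, $|\kappa|\le0.111$. Set
\[
X=\int_{\tau_*}^1\gamma'^2\omega_0\,d\mu,\qquad Y=\int_1^\infty W\gamma'^2\omega_0\,d\mu .
\]
We have $\av J=\Phi^0+2S+\av\Theta$ with $\Phi^0\le0$. Applying Lemma \ref{gain} to $(2-\kappa)S$, we get
\begin{equation}\label{start}
\av J\le\kappa S+\av\Theta-0.26X-1.453Y .
\end{equation}
We estimate the contributions $I_1,I_2,I_3$ to $\kappa S+\av\Theta$ of the three ranges $\tau\le\tau_*$, $\tau_*\le\tau\le1$ and $\tau\ge1$.

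\emph{The range $\tau\le\tau_*$.} For $s\le\sqrt\tau$ we have $g''(s)\le-2e^\tau(1-\tau)/s^3$. Hence \eqref{taylor} gives
\[
\kappa g'(R_0)d+\Theta\le\frac{e^\tau(1-\tau)}{R_0}\Big(q|\beta|-\frac{\beta^2(3+2\beta)}{(1+\beta)^2}\Big),\qquad q=\frac{|\kappa|}{1-\tau}\le0.39 .
\]
The bracket is negative for $\beta\ge\frac15$. For $\beta\le\frac15$ it is at most $q|\beta|-\frac94\beta^2\le q^2/9$. Moreover
\[
\av{1/R_0-1/\sqrt\tau}\le\av{g(\sqrt\tau)-g(R_0)}\le0.082 .
\]
Therefore
\[
I_1\le\beta_1^2\Big(\int_{3/8}^{\tau_*}\frac{d\mu}{1-\tau}+0.082\,\frac{e^{\tau_*}}{1-\tau_*}\Big)\le(1.84+0.58)\beta_1^2 .
\]

\emph{The range $\tau_*\le\tau\le1$.} Here $\Theta\le0$, $e^{-0.1}/\sqrt{0.9}\le\omega_0\le1$ and $2.31\le\omega_0\varrho\le3.11$. Also $\int_{\tau_*}^1\omega_0\,d\mu\ge0.79$. Integrating by parts and using the Cauchy--Schwarz inequality, we find
\[
I_2\le-2.37\beta_1^2+3|\beta_1|\int_{\tau_*}^13.11(\tau-\tau_*)|\gamma'|\,d\tau\le-2.37\beta_1^2+|\beta_1|\sqrt{0.312X}\le-2.07\beta_1^2+0.26X .
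\]

\emph{The range $\tau\ge1$.} Put $s=\tau-1$ and $\omega=\max\{\omega_0,\omega_1\}$. Then
\[
\varrho=C_1(s+\tfrac58)e^{-3s},\quad C_1=3.886\ldots,\qquad0.9668e^{-0.07s}\le\omega_0\le\omega\le1,\qquad\int_1^\infty\omega_0\,d\mu\ge1.16 .
\]
By \eqref{theta}, $\Theta e^{-z}dz\le3s\beta^2\omega\,d\mu$. Expanding $\beta=\beta_1+\gamma$ and using \eqref{mu}, we obtain
\begin{equation}\label{I3}
I_3\le(1.674-3.48)\beta_1^2+\beta_1\int_1^\infty\gamma'\Psi\,d\tau+3\int_1^\infty s\gamma^2\omega\,d\mu,\qquad\Psi(\tau)=\int_\tau^\infty(6s\omega-3\omega_0)\,d\mu .
\end{equation}
Since $-(3-6s)_+\le6s\omega-3\omega_0\le6.21s-2.9$, we have
\[
-3\varrho(1)(\tfrac12-s)_+^2\le\Psi\le C_1e^{-3s}s(2.07s+1.71).
\]
Now use $(2.07s+1.71)^2\le4.29W$ and $s+\frac58\ge1.58\sqrt s$, together with $W\omega_0\varrho\ge1.7$ for $s\le\frac12$. This gives
\[
\int_1^\infty\frac{\Psi^2\,d\tau}{W\omega_0\varrho}\le10.92\int_0^\infty s^{3/2}e^{-2.93s}ds+0.2\le1.2 .
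\]
So the middle term in \eqref{I3} is at most $0.4Y+0.75\beta_1^2$.

For the last term we need two facts. First, $(t-\frac12)/(8t-3)$ is increasing in $t$ and $h_i\ge8R_i^2-3$, so
\[
\tau(\log\omega_i)'=(R_i^2-\tfrac12)\,\bar h/h_i-(\tau-\tfrac12)\le0 .
\]
Thus $\omega$ is nonincreasing. Second, $\log(\omega/\omega_0)\le(2\tau-1)|\beta|$, while \eqref{band} and \eqref{bprime} give $|\gamma'|\le0.291/(7.44\tau-3)$. Hence $|\gamma'|(\omega-\omega_0)\le0.08|\beta|\omega$.

Let $n=1+2.7s+2.2s^2$ and $k=n/2s$. By the second fact and Young's inequality,
\[
2k\gamma\gamma'\omega\le1.053W\gamma'^2\omega_0+\Big(1.05\frac{k^2}W+0.16k\Big)\gamma^2\omega+0.064W\beta_1^2 .
\]
The function $k\gamma^2\omega\varrho$ vanishes at $s=0$ and at infinity, and $\int_1^\infty W\,d\mu\le2.4$. Integrating its derivative and using $\omega'\le0$, we get
\[
\int_1^\infty L\gamma^2\omega\,d\mu\le1.053Y+0.16\beta_1^2,\qquad L=\Big(2.84-\frac1{s+5/8}\Big)k-k'-1.05\frac{k^2}W .
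\]
Since $n\le(s+\frac58)(2.2s+1.6)$ and $n^2\le W(4.84s^2+3.75s+1.42)$,
\[
4s^2(L-3s)\ge0.496s^3+1.454s^2-1.458s+0.509>0 .
\]
Thus the last term in \eqref{I3} is at most $1.053Y+0.16\beta_1^2$, and so $I_3\le-0.89\beta_1^2+1.453Y$.

Inserting the three estimates in \eqref{start} gives $\av J\le(2.42-2.07-0.89)\beta_1^2\le0$.
\end{proof}

\section{Proof of the main results}\label{s5}

We now normalize so that $\lambda_1=4$, $0<\lambda\le1$ and $x_0=0$. For $x,y\in\Omega$ define
\[
T(t_0)=\int_{t_0}^\infty e^{\lambda t}P(t)\Big(\frac{R_0(U(t))H(t)}{t^2}-\frac\lambda{\sqrt t}\Big)dt,
\]
where $P$, $U$, $H$ and $R$ refer to the pair $(x,y)$. Proposition \ref{key} states that $T(0)\ge0$.

\begin{Prop}\label{tail}
We have $T(t_0)\ge0$ for all $t_0\ge0$, with strict inequality for $t_0\ge3/8$.
\end{Prop}

\begin{proof}
\textbf{Step 1. Large times.} Let $A(t)=P(t)^{-1}\int_t^\infty e^sP(s)s^{-1/2}ds$. By Lemma \ref{hazard},
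\[
A(t)\le\bar A(t):=e^tt^{-3/2}\big(\tfrac t3+\tfrac19\big).
\]
The function $\bar A$ is log-convex. With $z_0=U(t_0)$, we have
\begin{equation}\label{Tl}
\frac{T(t_0)}{\lambda P(t_0)}\ge\av{\frac{e^{\lambda R^2}}{\lambda R^2}R_0}_{z_0}-e^{(\lambda-1)t_0}A(t_0)\ge0.59\,e\av{\sqrt\tau}_{z_0}-A(t_0),
\end{equation}
by Lemma \ref{lower}. Here $\av{\sqrt\tau}_{z_0}=\tau_0^{1/2}+\tau_0^{-3/2}(\tau_0/8+1/32)$ with $\tau_0=\tau(z_0)$, and this is increasing in $z_0$.

For $3/8\le t_0\le1$ the right side of \eqref{Tl} is at least $1.52-1.5>0$. For $R^2\ge t_0\ge1$ we have $e^{\lambda R^2}/(\lambda R^2)\ge e^{\lambda t_0}/t_0$, and $\tau_0\ge t_0$. So for $t_0\ge1$ the middle expression in \eqref{Tl} is at least $e^{\lambda t_0}t_0^{-1/2}(0.59-\frac49)>0$.

If $T$ takes a negative value, it therefore has a negative minimum at some $t_0\in(0,3/8)$. We exclude this in two cases.

\textbf{Step 2. The case $N(t_0)\le1/4$.} Put $r=R_0(z_0)$. From $T'(t_0)=0$ we get $rH(t_0)=\lambda t_0^{3/2}$. Since $T(0)>T(t_0)$ and $R_0$ is increasing,
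\[
re^{\lambda t_0}\int_0^{t_0}\frac{dN(t)}t>\lambda\int_0^{t_0}e^{\lambda t}P(t)\frac{dt}{\sqrt t}.
\]
Eliminating $r$, we obtain
\begin{equation}\label{head}
t_0\int_0^{t_0}\frac{dN(t)}t>2H(t_0)\int_0^1e^{-\lambda t_0(1-s^2)-U(t_0s^2)}ds .
\end{equation}
On $(0,t_0]$, Lemma \ref{nbu} gives $H\ge1.43N\ge U$. Hence $U(t_0s^2)\le s^2\log\frac43$. By Jensen's inequality, the right side of \eqref{head} is at least
\[
2.86\,e^{-1/4}(3/4)^{1/3}N(t_0)>2N(t_0).
\]
The left side equals $N(t_0)+t_0\int_{1/t_0}^\infty N(1/\theta)\,d\theta$. We use $N\le U$, the convexity of $U$ in $\theta$, and Lemma \ref{nbu}. With $N=N(t_0)\le\frac14$, the trapezoidal rule bounds the left side by
\[
N-\tfrac12\log(1-N)-\sum_{k\ge2}\log(1-N^k)\le1.92N .
\]
This is a contradiction.

\textbf{Step 3. The case $N(t_0)\ge1/4$.} Now $\tau_0\ge0.65$, so $0.59\,e\av{\sqrt\tau}_{z_0}>1.635$. By \eqref{Tl} it suffices to show that $A\le1.63$ on $[t_0,1]$.

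On $[\frac13,1]$ we have $A\le\bar A\le1.62$. For $t\ge t_0$, Lemma \ref{nbu} gives $P(2t)/P(t)\le(1+\sqrt{N(t)})^{-1}\le\frac23$. Therefore
\[
A(t)\le a(t)+\tfrac23A(2t),\qquad a(t)=\int_t^{2t}e^ss^{-1/2}ds,
\]
and $a$ is increasing. Hence, for $t\ge t_0$,
\begin{align*}
A(t)&\le a(\tfrac13)+\tfrac23\bar A(0.56)\le0.786+0.830&&\text{if }0.28\le t\le\tfrac13,\\
A(t)&\le a(0.28)+\tfrac23\bar A(0.4)\le0.665+0.962&&\text{if }0.2\le t\le0.28 .
\end{align*}
For $t\le0.2$ we have $a(t)\le0.5$, so $A(2t)\le1.63$ implies $A(t)\le1.63$. Induction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Extend $f$ by zero, and let $u_\varepsilon$ solve the same Dirichlet problem in $\Omega_\varepsilon=(1+\varepsilon)\Omega$. By $W^{2,p}$ estimates, $u_\varepsilon((1+\varepsilon)\,\cdot)\to u$ in $C^1(\overline\Omega)$. Hence $u_\varepsilon=\varepsilon(x\cdot\nu)|\nabla u|+o(\varepsilon)$ on $\partial\Omega$, and Green's formula gives
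\begin{equation}\label{had}
\int_\Omega f(u_\varepsilon-u)=\int_{\partial\Omega}u_\varepsilon|\nabla u|=\varepsilon\int_{\partial\Omega}x\cdot\nu\,|\nabla u|^2+o(\varepsilon).
\end{equation}

Fix $x\ne y$, and put $\delta=|x-y|^2/4$ and $C_2=(4\pi)^{-3/2}$. Then
\[
G_\lambda(x,y)=2C_2\av{\int_0^Rg_\lambda'(s)e^{-\delta/s^2}ds}.
\]
Let $\ell$ be the segment from $x$ to $y$. Suppose that the path $\ell+RB^1$ and the path $R_0B^0$ both lie in $\Omega$. Then their combination $B=(RB^1+\varepsilon R_0B^0)/(R+\varepsilon R_0)$ satisfies
\[
\ell+(R+\varepsilon R_0)B\subset\Omega+\varepsilon\Omega=\Omega_\varepsilon .
\]
By Lemma \ref{sqrt}, the function $R_{xy}$ of the domain $\Omega_\varepsilon$ is therefore at least $R+\varepsilon R_0$. Fatou's lemma and \eqref{had} now give
\[
\int_{\partial\Omega}x\cdot\nu\,|\nabla u|^2\ge2C_2\iint f(x)f(y)\av{g_\lambda'(R)e^{-\delta/R^2}R_0}dx\,dy .
\]
On the other hand, $(-\Delta-\lambda)^{-2}=\int_0^\infty te^{\lambda t}e^{t\Delta}dt$, so
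\[
\int_\Omega u^2=C_2\iint f(x)f(y)\int_0^\infty e^{\lambda t-\delta/t}P(t)\frac{dt}{\sqrt t}\,dx\,dy .
\]
Subtracting and integrating by parts in $t$, we arrive at
\[
\int_{\partial\Omega}x\cdot\nu\,|\nabla u|^2-2\lambda\int_\Omega u^2\ge2C_2\iint f(x)f(y)\int_0^\infty T(t)\,\frac\delta{t^2}e^{-\delta/t}dt\,dx\,dy .
\]
The right side is positive by Proposition \ref{tail}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{ball}]
Let $u$ be a positive solution of $-\Delta u-\lambda u=f$, where $f=u^q$ or $f=(|x|^{-\alpha}*u^p)u^{p-1}$. For every $x_0\in\Omega$, the Pohozaev identity (see \cite{BN,GY,G}) reads
\[
\int_{\partial\Omega}(x-x_0)\cdot\nu\,|\nabla u|^2=2\lambda\int_\Omega u^2-(1-\theta)\int_\Omega fu,
\]
with $\theta=6/(q+1)$ and $\theta=(6-\alpha)/p$, respectively. For critical or supercritical exponents $\theta\le1$. If $\lambda\le0$, this contradicts Hopf's lemma. If $0<\lambda\le\lambda_1/4$, it contradicts Theorem \ref{linear}. This proves Theorem \ref{main}.

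In the ball of radius $\rho$ centered at $0$, we have $4\pi\phi_\lambda(0)=-\sqrt\lambda\cot(\rho\sqrt\lambda)$. This is positive for $\lambda_1/4<\lambda<\lambda_1$. For such $\lambda$, a solution of \eqref{ch} exists by the implication $(1)\Rightarrow(3)$ of \cite[Theorem 1.1]{G}, which is proved there for all $\alpha\in(0,3)$. Testing the equation with $\psi$ excludes $\lambda\ge\lambda_1$, and Corollary \ref{ball} follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AdP} G. Ageno and M. del Pino, \emph{Infinite time blow-up for the three dimensional energy critical heat equation in bounded domains}, arXiv:2301.10442.
\bibitem{AB} M. S. Ashbaugh and R. D. Benguria, \emph{A sharp bound for the ratio of the first two eigenvalues of Dirichlet Laplacians and extensions}, Ann. of Math. 135 (1992), 601--628.
\bibitem{BP} R. E. Barlow and F. Proschan, \emph{Statistical Theory of Reliability and Life Testing}, Holt, Rinehart and Winston, 1975.
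\bibitem{Bo} C. Borell, \emph{Greenian potentials and concavity}, Math. Ann. 272 (1985), 155--160.
\bibitem{BL} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.
\bibitem{Br} H. Brezis, \emph{Elliptic equations with limiting Sobolev exponents---the impact of topology}, Comm. Pure Appl. Math. 39 (1986), S17--S39.
\bibitem{BN} H. Brezis and L. Nirenberg, \emph{Positive solutions of nonlinear elliptic equations involving critical Sobolev exponents}, Comm. Pure Appl. Math. 36 (1983), 437--477.
\bibitem{Ch} G. Chiti, \emph{A reverse H\"older inequality for the eigenfunctions of linear second order elliptic operators}, Z. Angew. Math. Phys. 33 (1982), 143--148.
\bibitem{D} O. Druet, \emph{Elliptic equations with critical Sobolev exponents in dimension 3}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 19 (2002), 125--142.
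\bibitem{DL} O. Druet and P. Laurain, \emph{Stability of the Poho\v zaev obstruction in dimension 3}, J. Eur. Math. Soc. 12 (2010), 1117--1149.
\bibitem{E} A. Ehrhard, \emph{Sym\'etrisation dans l'espace de Gauss}, Math. Scand. 53 (1983), 281--301.
\bibitem{GY} F. Gao and M. Yang, \emph{The Brezis--Nirenberg type critical problem for the nonlinear Choquard equation}, Sci. China Math. 61 (2018), 1219--1242.
\bibitem{G} J. Gao, \emph{Existence and asymptotics for the upper critical Choquard equation in dimension three}, arXiv:2603.24089.
\bibitem{MS} V. Moroz and J. Van Schaftingen, \emph{A guide to the Choquard equation}, J. Fixed Point Theory Appl. 19 (2017), 773--813.
\bibitem{Sp} R. P. Sperb, \emph{Maximum Principles and Their Applications}, Academic Press, 1981.
\bibitem{T} G. Talenti, \emph{Elliptic equations and rearrangements}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 3 (1976), 697--718.
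\bibitem{W} X.-J. Wang, \emph{Sharp constant in a Sobolev inequality}, Nonlinear Anal. 20 (1993), 261--268.
\bibitem{WY} Y. Wu and M. Yang, \emph{Blow-up asymptotics for a critical Hartree-type Br\'ezis--Nirenberg problem in dimension three}, arXiv:2607.25759.
\end{thebibliography}

\end{document}
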